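# Anderson localization for quantum percolation and for singular lattice potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjacency operator of Bernoulli site or bond percolation on $\mathbb Z^d$ is localized near its spectral edges, for every $d\ge2$ and every $p<1$. The same argument localizes the whole spectrum of the Anderson model at strong disorder, for every bounded single-site law without large atoms. For the Anderson–Bernoulli model near the edge, it gives almost exponential dynamical localization and almost Hölder continuity of the integrated density of states. The Wegner estimate, which is false for percolation, is replaced by a rank-reduction estimate for boundary response matrices.

## 1. Introduction

### 1.1 Previous results

David, Gloria and Mayboroda [DGM] construct the landscape function of $-\Delta+\lambda V$ on $\mathbb R^d$ by proving exponential decay of the Green function at the bottom of the spectrum. They need no regularity of the single-site law, and their decay rate is uniform up to the hard-obstacle limit $\lambda=\infty$. We ask whether localization, a statement inside the spectrum, is equally robust. We prove that it is on the lattice, where the hard-obstacle limit is site percolation.

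*Quantum percolation* goes back to de Gennes, Lafore and Millot [GLM] in 1959. Lifshitz tails are known [KM, MS]. The infinite cluster carries finitely supported eigenfunctions, and the density of states has a dense set of atoms [CCFST, Ve]. So both the Wegner estimate and unique continuation fail. To our knowledge, continuous spectrum had not been excluded in any subinterval of the spectrum, for any supercritical $p$ on $\mathbb Z^d$. On regular trees, Becker and Oltman [BO] recently excluded absolutely continuous spectrum slightly above $p_c$.

*Edge localization for Bernoulli potentials* is due to Bourgain and Kenig [BK] on $\mathbb R^d$, Ding and Smart [DS] on $\mathbb Z^2$, Li and Zhang [LZ] on $\mathbb Z^3$, and Li, Liu and Zhang [LLZ] on every $\mathbb Z^d$. These proofs use quantitative unique continuation and give power-law probability bounds. Accordingly, [LLZ] bounds the expectation of only small powers of the transport moments. For discrete laws in $d\ge2$, the moduli of continuity of the integrated density of states known to us are inverse powers of $\log(1/\varepsilon)$ [CS, Im].

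*Localization of the whole spectrum at strong disorder* is known for laws with a quantitative modulus of continuity [FS, CKM, DK, AM]. Imbrie [Im] proved it for the uniform law on many equally spaced points. For Bernoulli potentials on $\mathbb Z^2$, Li [Li] proved localization away from finitely many energy windows. The preprint [OA] announces pure point spectrum on $\mathbb Z^2$ at every disorder, for the uniform law on an interval.

### 1.2 Results

Fix $d\ge2$. Let $|x|$ be the sup norm, $\Lambda_L(x)=\{y:|y-x|\le L\}$, and $A$ the adjacency operator of $\mathbb Z^d$. We consider three random operators on $\ell^2(\mathbb Z^d)$, each with an energy interval $I$.

- **(P)** $H=-A_\omega$, where $A_\omega$ is the adjacency operator of site or bond percolation with parameter $p\in(0,1)$. Closed sites are isolated vertices. Here $I=[-2d,-2d+\delta]$.
- **(E)** $H=V-A$, where the $V_x$ are i.i.d., bounded and nonconstant, with $\min\operatorname{supp}V_x=0$. Here $I=[-2d,-2d+\delta]$.
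- **(S)** $H=\lambda V-A$, where the $V_x\in[0,1]$ are i.i.d. Here $I=[-2d,\lambda+2d]$, which contains the spectrum.

The eigenfunction correlator is
$$Q(x,y)=\sup_{f\text{ Borel},\ |f|\le1}|\langle\delta_y,f(H)1_I(H)\delta_x\rangle| .$$

**Theorem 1.** In (P), for every $p\in(0,1)$ there are $\delta,\mu,C>0$ such that for all $x,y$,
$$\mathbb P\big(Q(x,y)>e^{-\mu|x-y|}\big)\le C\exp\big(-|x-y|^{1/(3d)}\big).$$

For $p>p_c$ the infinite cluster contains arbitrarily large open cubes, so its spectrum contains $I$. The upper edge follows by bipartite symmetry.

**Theorem 2.** There are $p_*>0$ and $b<\infty$, depending only on $d$, with the following property. Consider either

- (E), with $\delta>0$ small enough depending on the law; or
- (S), with every atom of the law of mass less than $p_*$, and $\lambda$ large enough depending on the law.

Then there are $\mu,C>0$ such that for $|x-y|\ge2$,
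$$\mathbb P\big(Q(x,y)>e^{-\mu|x-y|}\big)\le C\exp\big(-|x-y|/\log^b|x-y|\big).$$
Moreover, the density of states $\nu(\cdot)=\mathbb E\langle\delta_0,1_{\cdot}(H)\delta_0\rangle$ satisfies, for all small $\varepsilon$,
$$\sup_{E\in I}\nu([E-\varepsilon,E+\varepsilon])\le\exp\Big(-\frac{\log(1/\varepsilon)}{(\log\log(1/\varepsilon))^{b}}\Big).\tag{1.1}$$

In particular, (S) covers every bounded atomless law, however singular. For Bernoulli potentials with values $\{0,\lambda\}$ in (E), the proof gives $\delta$ and $\mu$ independent of $\lambda\ge1$.

**Corollary.** In the settings of Theorems 1 and 2, almost surely the range of $1_I(H)$ has an orthonormal basis of exponentially decaying eigenfunctions. For all $k,s>0$,
$$\mathbb E\sup_{t\in\mathbb R}\big\||x|^ke^{-itH}1_I(H)\delta_0\big\|^s<\infty .$$

Spectral localization in (E) is known from the works above. What is new in that case is the probability bound, the finiteness of all moments, and (1.1). We do not treat the continuum or two-valued laws in (S), and (1.1) falls just short of Hölder continuity.

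### 1.3 Method

We partition space into random finite tiles and eliminate their interiors. Each tile leaves a response matrix on its boundary sites, which we call ports. This matrix does not see finitely supported eigenfunctions inside the tile, nor the random variables at the ports. If all response matrices are contractions, solutions decay in the graph distance between tiles. This distance plays the role of the chemical distance in [DGM].

The main new step is Lemma 4. Merging a tile with a shell of contracting tiles removes, in expectation, a fixed fraction of its noncontracting directions. These directions are renormalized at each step, so no lower bound on eigenfunctions is needed.

Schur complements, hierarchies of resonant clusters and the removal of resonances by successive shells are used in [FS, Im]. Unrevealed sites are used in [BK], and a martingale argument for a hierarchical Bernoulli model in [LSZ].

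## 2. Tiles and response matrices

Call a site even or odd according to the sum of its coordinates. All three models have the form
$$(H\psi)(x)=v_x\psi(x)-\sum_{y\sim x}\sigma_x\sigma_ya_{xy}\psi(y),\qquad \sigma_x,\ a_{xy}=a_{yx}\in\{0,1\}.$$
Here the pairs $\omega_x=(\sigma_x,v_x)$ and the stars $(a_{xy})_{y\sim x}$ of the even sites $x$ are all independent.

In (E) and (S), $\sigma\equiv a\equiv1$. For site percolation, $v\equiv0$ and $a\equiv1$. For bond percolation, put $v\equiv0$, and $\sigma=1$ on odd sites. At an even site $x$, let $\sigma_x=0$ with probability $(1-p)^{2d}$. Let its star consist of $2d$ independent Bernoulli($p$) variables conditioned not all to vanish. Every edge has exactly one even endpoint, so the products $\sigma_xa_{xy}$ are i.i.d. Bernoulli($p$).

Write $H_X$ for the restriction of $H$ to $X$. Call $E$ *generic* if almost surely it is not an eigenvalue of any $H_X$ with $X$ finite. All but countably many $E$ are generic. In Sections 2–5 we fix a generic $E$ and work with real functions. For a constant $\theta>0$, put
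$$t_x=\frac{\theta\sigma_x}{v_x-E}.$$

A *tile* $T$ is a finite nonempty set of odd sites. For even $x$, let $m_T(x)$ be the fraction of the $2d$ neighbours of $x$ that lie in $T$. Define the *ports*, *interior* and *closure* of $T$ by
$$\partial T=\{0<m_T<1\},\qquad T^\circ=T\cup\{m_T=1\},\qquad \bar T=T^\circ\cup\partial T .$$
Every neighbour of $T^\circ$ lies in $\bar T$.

A *tiling* is a partition of the odd sites into tiles, so that $\sum_Tm_T=1$. Two tiles are adjacent if they share a port. This defines *chains* of tiles and the *tile distance*. Diameters of tiles and chains always refer to the union of the closures.

Define $B_T:\mathbb R^{\partial T}\to\mathbb R^{T^\circ}$ by $(B_Tf)(y)=\sum_{x\in\partial T,\,x\sim y}\sigma_ya_{xy}f(x)$. The *response matrix* and its normalization are
$$S_T=\theta^{-1}B_T^*(H_{T^\circ}-E)^{-1}B_T,\qquad \hat S_T=m_T^{-1/2}S_Tm_T^{-1/2}.$$
These are symmetric matrices on $\partial T$, extended by zero when needed. They do not depend on $\omega_x$ for $x\in\partial T$.

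Suppose $(H-E)\psi=0$ on $T^\circ$, and put $f=\sigma\psi$. Then $\psi|_{T^\circ}=(H_{T^\circ}-E)^{-1}B_Tf$. Hence, if the equation holds at a port $x$ and in the interiors of all tiles having $x$ as a port,
$$f(x)=t_x\sum_T(S_Tf)(x).\tag{2.1}$$

We allow a rule that *marks* an even site $x$ according to the value of $\omega_x$. Marks are needed only in (S). Let $n_\varrho(T)$ be the number of eigenvalues of $\hat S_T$ outside $[-\varrho,\varrho]$. Call $T$ **$\varrho$-safe** if it has no marked port and $n_\varrho(T)=0$. The second condition says that $-\varrho m_T\le S_T\le\varrho m_T$.

A *cell* is the set of odd sites of a cube $\ell z+\{1,\dots,\ell\}^d$, $z\in\mathbb Z^d$. Our hypotheses involve integers $2\le\ell<N$ and a number $0<\rho\le1-1/N$.

- **(H1)** Conditionally on an even site $x$ being unmarked, $|t_x|\le1$, and $t_x$ lies in any given closed interval of length $\rho^N$ with probability at most $1-1/N$.
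- **(H2)** Each cell is $\rho^2$-safe with probability at least $1-e^{-\sqrt N}$.

**Theorem 3.** There are $N_0,b_0$, depending only on $d$, such that the following holds under (H1) and (H2) with $N\ge N_0$. For every $R\ge R_0(d,N)$ there is a random tiling in which:

1. every tile has diameter at most $R$;
2. every chain of $j$ tiles has diameter at most $2Nj+R$;
3. the tile of any given odd site is $\rho$-safe with probability at least $1-\exp(-R/\log^{b_0}R)$.

We prove this in Sections 3 and 4.

## 3. Rank reduction

Let $D$ be a tile of a tiling, and let $h\ge1$. Let $T_0=D,T_1,T_2,\dots$ be the tiles at tile distance at most $h$ from $D$, and let $D'$ be their union. Write
$$W=\bigcup_i\partial T_i=X\sqcup\partial D',\qquad X=W\cap D'^\circ .$$
Then $\partial D\subset X$.

Suppose that all $T_i$ with $i\ge1$ are $\varrho$-safe, where $\varrho\le\rho$. Every site of $W$ is a port of one of them, so it is unmarked. Fix all variables except $(\omega_x)_{x\in X}$. Sample these independently, conditioned on being unmarked.

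**Lemma 4.** Assume (H1) and $N^2\rho^{2h}\le1/8$. Put $\eta=128N^4|X|\rho^{2h-N}$. For almost every value of the fixed variables,
$$\mathbb E\,n_{\varrho+\eta}(D')\le\Big(1-\frac1{64N^5}\Big)\,n_\varrho(D).$$

*Proof.* **Step 1: gluing.** On $W$ put $m=m_{D'}=\sum_im_{T_i}$, so that $m=1$ on $X$. Let $t$ be the diagonal matrix equal to $t_x$ on $X$ and to $0$ on $\partial D'$. Put $\tilde S=m^{-1/2}(\sum_iS_{T_i})m^{-1/2}$.

The matrix $1-\tilde St$ is invertible. Indeed, if $w\ne0$ were a null vector, then $tw\neq0$ would solve (2.1) on $X$ and extend to a null vector of $H_{D'^\circ}-E$.

Given $f$ on $\partial D'$, let $\psi=(H_{D'^\circ}-E)^{-1}B_{D'}f$. Let $F$ equal $f$ on $\partial D'$ and $\sigma\psi$ on $X$, and put $w=\sum_iS_{T_i}F$. As in (2.1), $F=f+tw$. Also $w=S_{D'}f$ on $\partial D'$. Since $m=1$ wherever $t\ne0$, we obtain
$$\hat S_{D'}=\big[(1-\tilde St)^{-1}\tilde S\big]_{\partial},\tag{3.1}$$
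where $[\cdot]_\partial$ denotes the block indexed by $\partial D'$.

**Step 2: separating the noncontracting directions.** Let $n=n_\varrho(D)$. By the spectral theorem,
$$S_D=S_D^0+U\Sigma^{-1}U^*,\qquad -\varrho m_D\le S_D^0\le\varrho m_D,$$
where $U:\mathbb R^n\to\mathbb R^{\partial D}$ is an isometry and $\Sigma$ is symmetric and invertible. Summing the form bounds over the tiles gives
$$\tilde S=S+U\Sigma^{-1}U^*,\qquad \|S\|\le\varrho .$$
The matrices $S,U,\Sigma$ do not depend on $t$. For any $t\in[-1,1]^X$, define
$$G=(1-St)^{-1}S,\qquad\Phi=(1-St)^{-1}U,\qquad M=\Sigma-U^*t\Phi .$$
Then $G$ and $M$ are symmetric, $\|G\|\le N-1$, and
$$\tfrac12|\xi|\le\|\Phi\xi\|\le N|\xi|\qquad(\xi\in\mathbb R^n).\tag{3.2}$$
In this proof, $|\cdot|$ on $\mathbb R^n$ is the Euclidean norm.

If $f$ is supported on $\partial D'$, then $w=Gf$ satisfies $w=S(f+tw)$. Thus $\|w\|^2\le\varrho^2(\|f\|^2+\|1_Xw\|^2)$, which gives
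$$\|[G]_\partial\|\le\varrho .\tag{3.3}$$
This proves the lemma if $n=0$. Assume $n\ge1$.

Let $\Phi_\partial$ consist of the rows of $\Phi$ indexed by $\partial D'$. The columns of $(St)^jU$ are supported on ports of tiles at tile distance at most $j$ from $D$. For $j<h$, none of these ports lies in $\partial D'$. The Neumann series therefore gives
$$\|\Phi_\partial\|\le N\rho^h.\tag{3.4}$$

Since $\det(1-\tilde St)=\det(1-St)\det(\Sigma^{-1}M)$, the matrix $M$ is almost surely invertible. The Woodbury identity turns (3.1) into
$$\hat S_{D'}=[G]_\partial+\Phi_\partial M^{-1}\Phi_\partial^* .$$

Put $\gamma=\rho^N$ and $\epsilon=\gamma/(128N^2|X|)$. Let $\Pi=1_{[-\epsilon,\epsilon]}(M)$. By (3.4),
$$\|\Phi_\partial M^{-1}(1-\Pi)\Phi_\partial^*\|\le N^2\rho^{2h}/\epsilon=\eta .$$
Together with (3.3), this shows that
$$n_{\varrho+\eta}(D')\le\operatorname{rank}\Pi.\tag{3.5}$$

**Step 3: changing one port.** Let $\phi_x\in\mathbb R^n$ be the transpose of the row of $\Phi$ at $x$. By (3.2) and (3.4), for every $t$,
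$$\sum_{x\in X}|\phi_x|^2\ge\frac n4-nN^2\rho^{2h}\ge\frac n8.\tag{3.6}$$

Let $t'$ differ from $t$ only at $x$. Put $\tau=t'_x-t_x$, and use primes for objects built from $t'$. From $\Phi'=\Phi+G(t'-t)\Phi'$ we get $\phi_x=(1-\tau G_{xx})\phi'_x$. Hence
$$|\phi_x|\le2N|\phi_x'|.\tag{3.7}$$

Using $U=(1-St)\Phi=(1-St')\Phi'$, we also get
$$M-M'=\Phi^*(1-tS)t'\Phi'-\Phi^*t(1-St')\Phi'=\tau\,\phi_x(\phi_x')^* .$$
Multiply by $\Pi$ on the left and by $\Pi'$ on the right. This gives
$$|\tau|\,|\Pi\phi_x|\,|\Pi'\phi'_x|\le2\epsilon.\tag{3.8}$$

**Step 4: averaging.** Fix all coordinates except $t_x$. By (3.8), the values of $t_x$ for which $|\Pi\phi_x|^2>2\epsilon/\gamma$ lie in an interval of length $\gamma$. By (H1), $t_x$ avoids this interval with probability at least $1/N$. By (3.7), the minimum of $|\phi_x|^2$ over $t_x$ is at least its mean divided by $4N^2$. Therefore
$$\mathbb E|(1-\Pi)\phi_x|^2\ge\frac1N\Big(\frac{\mathbb E|\phi_x|^2}{4N^2}-\frac{2\epsilon}\gamma\Big).$$
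Sum over $x\in X$ and use (3.2) and (3.6):
$$N^2\,\mathbb E(n-\operatorname{rank}\Pi)\ge\mathbb E\|\Phi(1-\Pi)\|_{\rm HS}^2\ge\frac1N\Big(\frac n{32N^2}-\frac1{64N^2}\Big)\ge\frac n{64N^3}.$$
The lemma follows from (3.5). ∎

## 4. Construction of the tiling

A random tiling is *explored* if it comes with a $\sigma$-field $\mathcal F$ that has two properties.

- $\mathcal F$ determines the tiling, all stars, all marks, and $\omega_x$ at every interior site of a tile.
- Given $\mathcal F$, the $\omega_x$ at ports are independent, each with its original law conditioned on whether $x$ is marked.

All response matrices are then $\mathcal F$-measurable. An explored tiling has *type* $(r,s,\varrho)$ if:

- **(a)** every tile has diameter at most $r$;
- **(b)** every chain of $j$ tiles has diameter at most $sj+r$;
- **(c)** the union $Z$ of the tiles that are not $\varrho$-safe satisfies $\mathbb P(x_1,\dots,x_j\in Z)\le e^{-j\sqrt r}$ whenever the $x_i$ are pairwise more than $r^3$ apart.

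Put $\alpha=3d+17$. Choose the integer $N_0(d)\ge64$ so large that the elementary inequalities in $r$ below hold for all $r\ge N_0$.

**Proposition 5.** Assume (H1). Let $r\ge N\ge N_0$ be an integer, let $r^{2\alpha}\le L\le\exp(r^{1/3})$, and suppose $\varrho':=\varrho+\rho e^{-r}\le\rho$. From a tiling of type $(r,s,\varrho)$ one can construct a tiling of type $(L,s+2/r,\varrho')$. For the new tiling, (c) holds with the stronger bound $\exp(-jL/r^\alpha)$.

*Proof.* Put
$$h=r^3,\qquad J=\lfloor L/r^7\rfloor,\qquad K=\lfloor L/r^{15}\rfloor,\qquad\varrho_j=\varrho+j\rho e^{-2r}.$$
Note that $\varrho_J\le\varrho'$. Call a tile of the given tiling *bad* if it is not $\varrho$-safe. Link two bad tiles if their closures are within distance $L$, and call the connected components *clusters*.

**The procedure.** Clusters with more than $K$ tiles are left alone. Every other cluster is treated separately, with all choices made by a fixed rule. Start by declaring one of its tiles *active*.

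In round $j=1,\dots,J$, merge the active tile $D$ with all current tiles at tile distance at most $h$. Call the result $D'$, and reveal the remaining variables in $D'^\circ$.

- If $D'$ is not $\varrho_j$-safe, it remains active.
- Otherwise it is *retired*, and we activate a bad tile of the cluster that has been neither absorbed nor activated. If none is left, the treatment *succeeds* and stops.

The treatment *fails* if it has not succeeded after $J$ rounds.

**Sizes.** Call active and retired tiles *new*. Let $\Delta$ be the sum of the diameters of the current new tiles of one cluster. An activation increases $\Delta$ by at most $r$.

Adding one layer of adjacent tiles increases $\Delta$ by at most $2r$. Indeed, any two points of the enlarged tile are joined through the previous tile and at most two added tiles. An added tile either has diameter at most $r$, or was new and now leaves the sum. Hence
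$$\Delta+Kr\le2Kr+2rhJ\le L/r^2.\tag{4.1}$$
This proves (a).

Each new tile contains a tile of its cluster, so it stays within $L/r^2$ of that cluster. Thus different treatments involve disjoint tiles and disjoint variables, and are independent given $\mathcal F$. The next variables to be revealed are always determined by those already revealed, and they become interior. So the resulting tiling is explored.

**Chains.** Take two points in a chain of $j$ tiles of the resulting tiling. Erasing loops, we may assume that no tile repeats. Suppose the chain contains new tiles from $c$ clusters.

New tiles from different clusters are more than $L/2$ apart. Passing between them uses at least $L/(2r)$ old tiles, so $c\le1+2rj/L$. There are at most $cK$ new tiles in the chain, and hence at most $cK+1$ runs of old tiles. By the old property (b) and (4.1), the two points are at distance at most
$$sj+r+cL/r^2\le(s+2/r)j+L .$$
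This proves (b).

**Probability of failure.** After round $j$, let $D_j$ be the active tile. Let $k_j$ count the bad tiles of the cluster that have been neither absorbed nor activated. Put
$$Y_j=\max\{1,n_{\varrho_j}(D_j)\}\,e^{rk_j},$$
and put $Y_j=0$ after success. Every tile closure has at most $L^d$ sites. So $Y_0\le e^{rK}$, and $Y_{j+1}\le L^de^{-r}Y_j$ whenever round $j+1$ absorbs one of these $k_j$ tiles or ends in a retirement.

Whether round $j+1$ absorbs such a tile is known before the round. If it does not, all absorbed tiles are $\varrho_j$-safe. Since $\rho^h\le e^{-r^2}$, Lemma 4 applies, with
$$\eta\le128r^4L^d\rho\,e^{-r^2}\le\rho e^{-2r}.$$
In this case $D'$ has no marked port. So either it is retired, or $Y_{j+1}=n_{\varrho_{j+1}}(D')e^{rk_j}$.

As $64N^5\le r^6$, in all cases
$$\mathbb E[Y_{j+1}\mid\text{past}]\le(1-r^{-6}+L^de^{-r})Y_j\le(1-\tfrac12r^{-6})Y_j .$$
Failure implies $Y_J\ge1$. Therefore
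$$\mathbb P(\text{failure}\mid\mathcal F)\le\exp\big(rK-\tfrac12Jr^{-6}\big)\le\exp(-L/r^{14}).\tag{4.2}$$

**Sparseness.** Let $Z'$ be the union of the resulting tiles that are not $\varrho'$-safe. If $x\in Z'$, one of two things happens.

1. The point $x$ lies in a cluster of more than $K$ tiles. Then $Z\cap\Lambda_{L^2}(x)$ has at least $K$ points. Among them are $K'=\lceil K/(3r^3)^d\rceil$ points that are pairwise more than $r^3$ apart.
2. The point $x$ is within $L/r^2$ of a cluster whose treatment failed. At most one cluster is that close to $x$, and a treated cluster has diameter at most $L^2$.

Let $x_1,\dots,x_j$ be pairwise more than $L^3$ apart. The points produced by the first alternative for different $x_i$ are more than $r^3$ apart. The clusters in the second alternative are distinct.

Sum over the alternatives and over the choices of points. Use (4.2) conditionally on $\mathcal F$, and then the old property (c). This gives
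$$\mathbb P(x_1,\dots,x_j\in Z')\le\Big(\big[(3L^2)^de^{-\sqrt r}\big]^{K'}+e^{-L/r^{14}}\Big)^j .$$
The square bracket is at most $e^{-1}$, and $K'\ge L/r^{\alpha-1}$. So the right side is at most $\exp(-jL/r^\alpha)\le e^{-j\sqrt L}$. ∎

*Proof of Theorem 3.* By (H2) and independence, the cells form an explored tiling of type $(N,N,\rho^2)$. Iterate Proposition 5 along the scales $r_0=N$, $r_{k+1}=r_k^{2\alpha}$. The parameters stay in range because
$$N+\sum_k2/r_k\le2N,\qquad\rho^2+\rho\sum_ke^{-r_k}\le\rho^2+\rho/N\le\rho .$$
Given a large $R$, stop at the first $k$ with $r_k\ge\log^3R$. Then $r_k\le\log^{6\alpha}R$, so $r_k^{2\alpha}\le R\le\exp(r_k^{1/3})$. Apply Proposition 5 once more, with $L=R$. The theorem follows with $b_0=6\alpha^2$. ∎

## 5. Verification of the hypotheses

In each model, $N$ and $\rho$ will not depend on the generic energy $E\in I$, and $\theta$ will be bounded on $I$.

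### Models (P) and (E)

Use no marks and take $\theta=-E$. We will have $\delta\le1$, so $1\le\theta\le2d$ and $t_x\in[0,1]$.

Choose $v_*\in(0,1]$ and $q>0$ such that, at an even site $x$, each of the following events has probability at least $q$:

- $\sigma_x=0$ or $v_x\ge v_*$, in which case we call $x$ an *obstacle*;
- $\sigma_x=1$ and $v_x\le v_*/2$.

The values of $t_x$ on these two events differ by at least $v_*/(16d)$.

Let $T$ be a cell. For $\psi$ on $\bar T$, write $\phi=\psi|_{T^\circ}$ and $f=\psi|_{\partial T}$, and put
$$\mathcal E(\psi)=\langle\phi,(H_{T^\circ}+2d)\phi\rangle-2\langle\phi,B_Tf\rangle+2d\langle f,m_Tf\rangle .$$
This equals $\sum_{x\in T^\circ}v_x\psi(x)^2$ plus one term for each edge $xy$ with $y\in T$. That term is $(\psi(x)-\psi(y))^2$ if the edge is present in $H_{T^\circ}$ or $B_T$, and $\psi(x)^2+\psi(y)^2$ otherwise. In both cases it is at least $\frac12(\psi(x)-\psi(y))^2$.

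Suppose $T^\circ$ contains an obstacle $z$. Then $v_*\psi(z)^2\le\mathcal E(\psi)$. Every site of $\bar T$ is joined to $z$ by at most $d\ell$ of the edges above. By Cauchy–Schwarz,
$$\mathcal E(\psi)\ge g\|\psi\|^2,\qquad g=c(d,v_*)\,\ell^{-d-1}\le1 .$$

Take $\delta=g/2$. For $E\in I$ we obtain
$$\langle\phi,(H_{T^\circ}-E)\phi\rangle-2\langle\phi,B_Tf\rangle+(2d-g)\langle f,m_Tf\rangle\ge\tfrac g2\|\phi\|^2 .$$
Thus $H_{T^\circ}-E>0$. Minimizing the left side over $\phi$ gives $0\le\theta S_T\le(2d-g)m_T$. Since $\theta\ge2d-g/2$,
$$\|\hat S_T\|\le1-\frac g{4d}\le\rho^2,\qquad\text{where }\rho:=1-\frac g{8d}.$$

Take $N=\lceil\ell^{d+3/2}\rceil$, so that $Ng\to\infty$ as $\ell\to\infty$. For large $\ell$ we have $N\ge\max(N_0,1/q)$, $\rho\le1-1/N$ and $\rho^N<v_*/(16d)$. This gives (H1).

The interior of a cell has no obstacle with probability at most $e^{-c\ell^d}$. For large $\ell$ this is at most $e^{-\sqrt N}$, because $d/2+3/4<d$. This gives (H2).

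For potentials with values $\{0,\lambda\}$ and $\lambda\ge1$, we can take $v_*=1$. Then $\delta$ and $N$ do not depend on $\lambda$.

### Model (S)

Take $N=N_0$, $\ell=2$ and $p_*=4^{-d}e^{-\sqrt{N_0}}$. All atoms have mass less than $p_*$. By compactness, there is $\kappa\in(0,1)$ such that $V_x$ lies in any closed interval of length $2\kappa$ with probability at most $p_*$.

Let $\lambda\ge2d$ and $u=E/\lambda\in[-1,2]$. Call a site *resonant* if $|V_x-u|<\kappa$, and mark the resonant even sites. Put $\theta=\lambda\kappa$ and $\rho=\kappa^2/2$.

At an unmarked site, $t_x=\kappa/(V_x-u)\in[-1,1]$. Two such values satisfy $|t_x-t'_x|\ge\kappa|V_x-V_x'|/4$. So confining $t_x$ to an interval of length $\rho^N\le\rho$ confines $V_x$ to an interval of length $2\kappa$. The conditional probability of this is at most $p_*/(1-p_*)\le1/2$, which gives (H1).

With probability at least $1-4^dp_*$, the closure of a cell has no resonant site. In that case, for $\lambda$ large,
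$$\|\hat S_T\|\le\frac{(2d)^3}{\theta(\theta-2d)}\le\rho^2 .$$
This gives (H2).

## 6. From tilings to localization

### 6.1 Inside a tile

For finite $X$, let $\mathcal N(X)$ be the span of the eigenfunctions of $H$ that are supported in $X$. Put $\beta=2d$ in (P), and $\beta=1$ in (E) and (S).

The following crude bound suffices, because Theorem 3 lets us take the tiles much smaller than the box under study. Its two proofs use the propagation argument of [CS] and the integrality argument of [Lü].

**Lemma 6.** There is $C_1$ such that, for $R\ge1$, $\operatorname{diam}X\le R$, $E\in I$ and $\phi\in\ell^2(X)\ominus\mathcal N(X)$,
$$\|\phi\|\le e^{C_1R^\beta}\|(H-E)\phi\|_{\ell^2(\mathbb Z^d)} .$$
In (E) and (S), $\mathcal N(X)=\{0\}$.

*Proof.* In (E) and (S), let $\phi$ be any function supported in $X$, and let $\phi_j$ be its restriction to $\{x_1=j\}$. Evaluating $(H-E)\phi$ on this hyperplane gives
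$$\|\phi_{j+1}\|\le C(\|\phi_j\|+\|\phi_{j-1}\|)+\|(H-E)\phi\| .$$
Iterating from two hyperplanes on which $\phi$ vanishes proves both claims.

In (P), put $n=|X|\le(R+1)^d$ and $B=1_{X^c}H1_X$. Consider
$$\Gamma=\sum_{j=0}^{n-1}H_X^jB^*BH_X^j .$$
By Cayley–Hamilton, $\ker\Gamma$ is the largest $H_X$-invariant subspace of $\ker B$. This subspace is $\mathcal N(X)$.

The matrix $\Gamma$ is positive semidefinite, has integer entries, and has norm at most $C^n$. The product of its nonzero eigenvalues is a positive integer. So each of them is at least $C^{-n^2}$. On the other hand,
$$\|BH_X^j\phi\|\le\|B\|\,\|(H_X^j-E^j)\phi\|+|E|^j\|B\phi\|\le C^{j+1}\|(H-E)\phi\| .$$
Comparing the resulting lower and upper bounds on $\langle\phi,\Gamma\phi\rangle$ proves the lemma. ∎

### 6.2 Decay at a fixed energy

Let $\Lambda=\Lambda_L(x)$ and $\Lambda^+=\Lambda_{L+1}(x)$, with $L$ an integer. Define
$$\mathcal D_{x,L}(E)=\max\big\{|\psi(x)|:\ \psi\in\ell^2(\Lambda^+),\ \|\psi\|\le1,\ \psi\perp\mathcal N(\Lambda),\ (H-E)\psi=0\text{ on }\Lambda\big\}.$$
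This quantity depends only on $H_{\Lambda^+}$.

Let $P_x$ be the orthogonal projection onto $\mathcal N(\Lambda)^\perp$. It commutes with $H$. Put $\mathcal K=\ell^2(\Lambda)\ominus\mathcal N(\Lambda)$. By duality,
$$\mathcal D_{x,L}(E)=\operatorname{dist}\big(P_x\delta_x,(H-E)\mathcal K\big).\tag{6.1}$$

The map $H-E$ is injective on $\mathcal K$ for every real $E$. By the Gram determinant formula for distance, $\mathcal D_{x,L}(E)^2$ is a ratio of polynomials in $E$ of degree at most $2|\Lambda|$. The denominator has no real zero, so $\mathcal D_{x,L}$ is continuous.

**Proposition 7.** Put $\mu_0=1/(16N^2)$. There is $c>0$ such that, for all large $L$ and every $E\in I$,
$$\mathbb P\big(\mathcal D_{x,L}(E)\ge e^{-\mu_0L}\big)\le\pi_L:=\exp\big(-cL^{1/\beta}/\log^{b_0}L\big).$$

*Proof.* First let $E$ be generic. Apply Theorem 3 with $R=c_1L^{1/\beta}$, where $0<c_1\le1/4$ and $C_1c_1^\beta\le1/(32N^2)$. By a union bound, outside an event of probability $\pi_L$, all odd sites of $\Lambda$ lie in $\rho$-safe tiles. Assume this, and let $\psi$ be as in the definition of $\mathcal D_{x,L}(E)$.

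Choose a tile $T$ with $x\in\bar T$, and put $j=\lfloor L/(4N)\rfloor$. Since $2N(j+1)+R\le L$, all tiles at tile distance at most $j$ from $T$ have closure in $\Lambda$.

Let $W_i$ be the set of ports of the tiles at tile distance at most $i$ from $T$. For $i\le j$, the sum of their response matrices has norm at most $\rho$. So (2.1), with $f=\sigma\psi$, gives $\|1_{W_i}f\|\le\rho\|1_{W_{i+1}}f\|$ for $i<j$. Hence
$$\|1_{\partial T}f\|\le\rho^j\le e^{-L/(8N^2)} .$$
On $\partial T$ we have $\psi=f$, because $\sigma_y=0$ forces $(v_y-E)\psi(y)=0$.

Next put $\phi=1_{T^\circ}\psi$, which is orthogonal to $\mathcal N(T^\circ)$. The function $(H-E)\phi$ equals $B_Tf$ on $T^\circ$, equals $-\theta\sigma S_Tf$ on $\partial T$, and vanishes elsewhere. Lemma 6 now gives, wherever $x$ lies in $\bar T$,
$$|\psi(x)|\le(2d+\theta)\,e^{C_1R^\beta}e^{-L/(8N^2)}\le\tfrac12e^{-\mu_0L}.$$

Thus $\mathbb P(\mathcal D_{x,L}(E)>\frac12e^{-\mu_0L})\le\pi_L$ for generic $E$. Generic energies are dense in $I$. Continuity and Fatou's lemma give the claim for every $E\in I$. ∎

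### 6.3 The correlator bounds in Theorems 1 and 2

We use two boxes, as in [DK]. Let $|x-y|$ be large and put $L=\lfloor(|x-y|-3)/2\rfloor$. The set
$$F_x=\{E\in I:\mathcal D_{x,L}(E)\ge e^{-\mu_0L}\}$$
is a union of at most $2|\Lambda|+1$ closed intervals, possibly degenerate. The sets $F_x$ and $F_y$ are independent. If they intersect, then a left endpoint of one belongs to the other. Conditioning on each in turn and using Proposition 7,
$$\mathbb P(F_x\cap F_y\ne\emptyset)\le2(2|\Lambda|+1)\pi_L.\tag{6.2}$$

We claim that
$$\|1_{I\setminus F_x}(H)P_x\delta_x\|^2\le|\Lambda^+|\,e^{-2\mu_0L}.\tag{6.3}$$
Consider the matrix-valued measure $\langle P_x\delta_u,1_{dE}(H)P_x\delta_w\rangle$, with $u,w\in\Lambda^+$. Write it as $\Theta(E)\,\tau(dE)$, where $\tau$ is its trace. Then $\tau(\mathbb R)\le|\Lambda^+|$, and $\Theta(E)$ is positive semidefinite with trace one.

For $\tau$-almost every $E$, the range of $\Theta(E)$ is orthogonal to $\mathcal N(\Lambda)$, because $P_x$ annihilates this space. By the spectral theorem, it is also orthogonal to $(H-E)\delta_u$ for every $u\in\Lambda$. Diagonalizing $\Theta(E)$ gives $\Theta_{xx}(E)\le\mathcal D_{x,L}(E)^2$. Integrating over $I\setminus F_x$ proves (6.3).

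The vector $(1-P_x)\delta_x$ lies in $\mathcal N(\Lambda_L(x))$. This space is $H$-invariant and its elements vanish at $y$. So in $\langle\delta_y,f(H)\delta_x\rangle$ we may replace $\delta_x$ by $P_x\delta_x$, for any bounded Borel $f$. Symmetrically, we may instead replace $\delta_y$ by $P_y\delta_y$.

Suppose $F_x\cap F_y=\emptyset$. Split $I$ into $I\setminus F_x$ and $F_x\subset I\setminus F_y$. Apply (6.3) at $x$ on the first part and at $y$ on the second. This gives
$$Q(x,y)\le2|\Lambda^+|^{1/2}e^{-\mu_0L}\le e^{-\mu_0|x-y|/3}.$$
With (6.2), this proves both correlator bounds, with $\mu=\mu_0/3$ and $b=b_0+1$. Bounded distances are absorbed into $C$. ∎

### 6.4 Proof of (1.1)

In (E) and (S), $P_0$ is the identity. Suppose $\mathcal D_{0,L}(E)<e^{-\mu_0L}$. By (6.1), there is $\phi$ supported in $\Lambda_L(0)$ with $\|\delta_0-(H-E)\phi\|<e^{-\mu_0L}$. Lemma 6 gives $\|\phi\|\le2e^{2C_1L}$. Hence
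$$\|1_{[E-\varepsilon,E+\varepsilon]}(H)\delta_0\|\le e^{-\mu_0L}+2\varepsilon e^{2C_1L}.$$
By Proposition 7,
$$\nu([E-\varepsilon,E+\varepsilon])\le\pi_L+\big(e^{-\mu_0L}+2\varepsilon e^{2C_1L}\big)^2 .$$
Take $L=\lfloor\log(1/\varepsilon)/(4C_1)\rfloor$. ∎

### 6.5 Proof of the Corollary

Since $Q\le1$, the correlator bounds show that $\|Q(0,y)\|_{L^s(\mathbb P)}$ decays faster than any power of $|y|$, for each $s\ge1$. The supremum over $t$ of the norm in the Corollary is at most $\sum_y|y|^kQ(0,y)$. By Minkowski's inequality, this sum has all moments.

By Borel–Cantelli, almost surely $Q(x,y)\le C_{\omega,x}e^{-\mu|x-y|}$ for all $x,y$. The RAGE theorem then shows that every vector $1_I(H)\delta_x$ lies in the pure point subspace.

For an eigenvalue $E\in I$, the vectors $1_{\{E\}}(H)\delta_x$, $x\in\mathbb Z^d$, span a dense subspace of the eigenspace. Each is bounded pointwise by $Q(x,\cdot)$. Gram–Schmidt produces an orthonormal basis of exponentially decaying eigenfunctions. ∎
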